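\documentclass[11pt]{article}
\usepackage[a4paper,margin=28mm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,bm,enumitem}
\usepackage[hidelinks]{hyperref}
\newcommand{\proofstep}[1]{\par\medskip\noindent\textit{#1.}\ }
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{mainthm}{Main theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\bC}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\ri}{\mathrm i}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\one}{\bm 1}
\newcommand{\bme}{\bm e}
\newcommand{\bmu}{\bm u}
\newcommand{\boxi}{\bm\xi}
\newcommand{\sS}{\mathsf S}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\newcommand{\av}[1]{\langle#1\rangle}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\diag}{diag}
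\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{\bf\Large Bulk universality of random regular graphs\\ of arbitrary degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $d$ be any function of $N$ with $3\le d\le N-4$. We show that the
eigenvalues of the uniform simple $d$-regular graph on $N$ vertices,
rescaled around any bulk energy, converge to the $\mathrm{Sine}_1$
process. Energies that are many mean spacings apart give independent
limits. Neither the range of degrees nor the separation condition can be
enlarged. It follows that the spacing histogram of a single graph converges
in probability to the GOE spacing law. The main new input is a Green
function bound free of logarithms, which we prove by exposing the edges one
at a time while each unexposed half-edge carries the self-energy of a tree.
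For growing degree, this bound and a switching expansion give the
microscopic loop equations. For bounded degree, we extend the marked
switching flow of He, Huang and Wang to several energies.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $A$ be the adjacency matrix of a graph drawn uniformly from the simple
$d$-regular graphs on $\{1,\dots,N\}$. The degree $d=d_N$ is an arbitrary
sequence such that $Nd$ is even and
\[
 3\le d\le N-4 .
\]
The all-ones vector $\one$ has eigenvalue $\lambda_1=d$. We write
$\lambda_2\ge\dots\ge\lambda_N$ for the eigenvalues on its orthogonal
complement.

Real symmetric random matrices of mean-field type are expected to share the
local statistics of the Gaussian Orthogonal Ensemble (GOE). This is a
theorem for Wigner matrices~\cite{BEYY}, for Erd\H os--R\'enyi graphs of
polynomial mean degree~\cite{HLY}, and, by work of Henheik and
Knowles~\cite{HK}, for Erd\H os--R\'enyi graphs of mean degree as small as
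$(\log N)^{2+\varepsilon}$.

For regular graphs of growing degree, the local semicircle law is due to
Bauerschmidt, Knowles and Yau~\cite{BKY}, who require $d\ge(\log N)^4$, and
it was carried up to $d=N/2$ by He~\cite{He}. Universality of gaps and of
energy-averaged correlations was obtained in~\cite{BHKY} for
$N^\varepsilon\le d\le N^{2/3-\varepsilon}$. Bourgade and Huang~\cite{BH}
showed that loop equations characterize the $\mathrm{Sine}_1$ process, and
deduced fixed-energy universality for $(\log N)^{24}\ll d\le N^{1/2}$.

For fixed degree, Jakobson, Miller, Rivin and Rudnick~\cite{JMRR}
conjectured that the spacing histogram of a typical graph approaches that of
the GOE. Local laws were proved in~\cite{BHY,HY}. Convergence to
$\mathrm{Sine}_1$, for each fixed $d\ge3$ at one fixed energy, was recently
established by He, Huang and Wang~\cite{HHW} and in~\cite{OAI}. Both proofs
rest on the entropy method of Backhausz and Szegedy~\cite{BS} and keep $d$
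fixed. To our knowledge, no form of bulk universality was known for
$1\ll d\le(\log N)^{24}$ or for $N^{2/3}\le d\le N/2$.

Here we treat all degrees, and several energies at once. Put
$d_*=\min(d,N-1-d)$ and
\begin{equation}\label{eq:norm}
 \wh\lambda_j=\frac{\lambda_j+d/(N-1)}{\sqrt{(d-1)(N-d-2)/N}},\qquad
 \varrho(E)=\frac{d_*(d_*-1)}{d_*^2-(d_*-1)E^2}\,
            \frac{\sqrt{4-E^2}}{2\pi}\,\mathbf 1_{|E|\le2}.
\end{equation}
The denominator is the one proposed in~\cite[Conjecture~1.5]{He}. The
function $\varrho$ is the Kesten--McKay density scaled to $[-2,2]$; it tends
to the semicircle density when $d_*\to\infty$. Define
\[
 \mu_{N,E}=\sum_{j=2}^N\delta_{N\pi\varrho(E)(\wh\lambda_j-E)},
\]
and let $\Theta_1$ be the $\mathrm{Sine}_1$ process of intensity $1/\pi$.

\begin{mainthm}[Joint point-process convergence for all degrees]
Fix $\kappa>0$ and $K\ge1$. Let $3\le d\le N-4$, and let
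$E_1,\dots,E_K\in[-2+\kappa,2-\kappa]$ be deterministic energies, possibly
depending on $N$, with $N|E_\nu-E_{\nu'}|\to\infty$ for $\nu\ne\nu'$. Then
\[
 (\mu_{N,E_1},\dots,\mu_{N,E_K})\ \Longrightarrow\
 (\Theta_1^{(1)},\dots,\Theta_1^{(K)})
\]
in law for the vague topology, where the $\Theta_1^{(\nu)}$ are independent
copies of $\Theta_1$.
\end{mainthm}

As the sequences are arbitrary, the convergence is uniform in the degree and
the energy. The main theorem of~\cite{HHW} corresponds to $K=1$ with $d$ and
the energy fixed. The range of degrees is optimal. Indeed, for $d=2$ every
eigenvalue in $(-2,2)$ has even multiplicity, for $d\le1$ there are at most
two distinct eigenvalues, and $d\ge N-3$ gives the complements of these
graphs. The separation is needed too: two measures centered $O(1/N)$ apart
are asymptotically translates of one another.

Two consequences are proved in Appendix~\ref{app}. Let $\mathfrak g$ be the
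GOE spacing law, that is, the law of $\pi^{-1}$ times a gap adjacent to the
origin under the Palm measure of $\Theta_1$.

\begin{theorem}[Correlation measures and empirical spacings]\label{th:cor}
Let $3\le d\le N-4$.

\noindent\textup{(i)} Fix $E\in(-2,2)$, $k\ge1$ and $\varphi\in C_c(\R^k)$.
The expected sum of $\varphi$ over ordered $k$-tuples of distinct particles
of $\mu_{N,E}$ converges to the corresponding expectation for $\Theta_1$.

\noindent\textup{(ii)} Let
$g_j=N\int_{\wh\lambda_{j+1}}^{\wh\lambda_j}\varrho(E)\dd E$ be the unfolded
gaps. Then
\[
 \frac1{N-2}\sum_{j=2}^{N-1}\delta_{g_j}\ \longrightarrow\ \mathfrak g
 \qquad\text{weakly, in probability.}
\]
\end{theorem}

Part (ii) is the prediction of~\cite{JMRR} for an individual graph. The gap
theorem of~\cite{HHW} identifies the expectation of this histogram for fixed
$d$; its concentration comes from the case $K=2$ above. We do not treat
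energies tending to $\pm2$, nor, for growing degree, the gap at one
prescribed label.

Slowly growing degrees are the hardest case. An expansion in $d^{-1/2}$ then
tolerates no loss that depends on $N$ alone, not even a logarithm. The next
estimate has no such loss.

\begin{theorem}[A Green function bound without logarithms]\label{th:green}
For $\kappa>0$ there are $c,C,d_0>0$ with the following property. Let
$d\ge d_0$ and $z=E+\ri\eta$, where $|E|\le2-\kappa$ and
$2d^{100}/N\le\eta\le1$. Let $U$ be the set of endpoints of two independent
uniformly chosen edges. Then
\[
 \PP\Bigl(\max_{x,y\in U}\bigl|\bigl((A/\sqrt{d-1}-z)^{-1}\bigr)_{xy}\bigr|>C\Bigr)
 \le(N\eta)^{-c\sqrt d}.
\]
\end{theorem}

\subsection{Proof ideas}

To prove Theorem~\ref{th:green}, we expose the edges in random order and
attach to each unexposed half-edge the self-energy of an infinite tree. The
Green function, compressed to the $n$ unexposed half-edges and recentered,
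is an $n\times n$ matrix $S$ with zero row sums. Joining half-edges $e$ and
$f$ changes $S_{ij}$ by about $S_{ie}S_{fj}+S_{if}S_{ej}$. This has mean
zero, and the Ward identity bounds its variance by $Cn^{-2}$. Each entry is
thus nearly a martingale with jumps $O(1/d)$, and it needs order $\sqrt d$
unusually large jumps to leave its initial range $O(d^{-1/2})$. All errors
are summable in $n$, so no logarithm of $N$ appears. We stop at
$n\asymp N\eta$. Given the whole graph, the remaining half-edges are a
uniform sample, and a second Ward identity shows that joining them has a
bounded effect.

This process is a discrete relative of the method of random
characteristics~\cite{vSW}. Its closest predecessor is the Bernoulli flow
of~\cite{HK} for Erd\H os--R\'enyi graphs. The tree self-energy is the tree
extension of~\cite{BHY,HY}.

Theorem~\ref{th:green} stops a power of $d$ above the scale $1/N$. When
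$d\to\infty$, we cover the remaining distance by a finite bootstrap in which
$d$, rather than $N$, is the large parameter. Both this bootstrap and the
loop equations come from one integration-by-parts formula for switchings, of
the kind used in~\cite{BHKYe,He,BH}. For dense graphs, a positive fraction
of switchings is forbidden. We remove this constraint using the spectral gap
and a Gram representation of the Green function.

For bounded $d$ there is no small parameter, and we build on~\cite{HHW}.
There, rotations of Gaussian eigenvector marks are conjugated by a switching
to give a stationary flow. We show that the marks at different energies are
independent, so that we may rotate them at one energy only. The conjugated
flow then fixes the spectrum at the other energies, and the loop equations
hold conditionally on it.

\subsubsection*{Logical dependencies of the proof}
Section~\ref{sec:exp} is self-contained. Section~\ref{sec:grow} uses
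\cite{He,TY} when $d>N^{1/200}$, and no outside result otherwise.
Section~\ref{sec:fixed} uses the entropy estimate, the spectral inputs and
the switching algebra of~\cite{HHW}. The limit is identified by
\cite[Theorem~1.5]{BH}. Each imported result is stated where it is used.

\subsubsection*{Organization and notation}
Theorem~\ref{th:green} is proved in Section~\ref{sec:exp}. The loop
equations are derived in Section~\ref{sec:grow} for growing degree and in
Section~\ref{sec:fixed} for bounded degree. Section~\ref{sec:id} completes
the proof of the main theorem. Symbols introduced in a section are local to
it unless we refer back to them. We write $\bme_i$ for coordinate vectors,
$|\cdot|$ for Euclidean length, $\|\cdot\|$ for the operator norm,
$\|\cdot\|_p$ for $L^p$ norms, and $P_\perp=I-N^{-1}\one\one^T$.

\subsubsection*{Resolvent conventions and elementary estimates}
Let $G(z)$ be the resolvent of a real symmetric matrix, possibly multiplied
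by an orthogonal projection commuting with it, and let $z=E+\ri\eta$ with
$\eta>0$. The Ward identity and Cauchy--Schwarz give
\begin{equation}\label{eq:ward}
 \sum_y|G_{xy}|^2=\frac{\Im G_{xx}}\eta,\qquad
 |\partial_zG_{xy}|=|(G^2)_{xy}|\le\frac{|G_{xx}|+|G_{yy}|}{2\eta}.
\end{equation}
For a vertex set $U$, put $\Gamma_U(z)=1+\max_{x,y\in U}|G_{xy}(z)|$.
By~\eqref{eq:ward}, $\log\Gamma_U$ is $1$-Lipschitz for the metric
$|\mathrm dz|/\eta$. In particular,
\begin{equation}\label{eq:mono}
 \Gamma_U(E+\ri\eta/u)\le u\,\Gamma_U(E+\ri\eta)\qquad(u\ge1).
\end{equation}
Since $\int_\eta^\infty(a^2+v^2)^{-1}\dd v\ge(|a|+\eta)^{-1}$, the matrix
$|G|=(G^*G)^{1/2}$ satisfies
\begin{equation}\label{eq:abs}
 |G(E+\ri\eta)|\le\sqrt2\int_\eta^\infty\Im G(E+\ri v)\,\frac{\mathrm dv}v .
\end{equation}

Nevanlinna functions are extended to the lower half-plane by reflection. As
in~\cite{BH}, such a function $s$ is \emph{particle-generated} if its
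representing measure is a locally finite counting measure. On compact
subsets of $\bC\setminus\R$, $s$ and its derivatives are bounded by
$C|s(\ri)|$. Tightness of $s(\ri)$ therefore implies tightness for locally
uniform convergence, and the same holds for matrix-valued functions. Locally
uniform convergence implies vague convergence of the representing measures,
so it preserves the particle-generated class.

\section{Green function bounds by edge exposure}\label{sec:exp}

In this section $z$ is as in Theorem~\ref{th:green}. Constants depend only
on $\kappa$, and $d_0$ is large compared with them. Let $m$ be the root of
$m^2+zm+1=0$ in the upper half-plane, and put
\[
 t=\frac1{\sqrt{d-1}},\qquad \theta=t(1-t^2m^2),\qquad
 m_d=\frac m{1-t^2m^2}=-\frac1{z+dt^2m}.
\]
We have $|m|\le1$ and $\Im m\ge c$. Since $|1\pm vm|\ge\Im m$ for real $v$,
\begin{equation}\label{eq:stab}
 |1-um^2|\ge c\qquad(0\le u\le1).
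\end{equation}

\subsection{The exposure process}

Give each vertex $d$ labelled half-edges. Let $\mathcal H$ be the set of all
$M=Nd$ half-edges, and let $v(a)$ be the vertex of $a\in\mathcal H$. Define
$J:\bC^N\to\bC^{\mathcal H}$ by $(J\bmu)_a=\bmu_{v(a)}$. Choose uniformly a
perfect matching of $\mathcal H$ among those that produce a simple graph,
and let $\Pi$ be its permutation matrix. Every simple $d$-regular graph
arises from $(d!)^N$ matchings, so we may take $A=J^T\Pi J$.

List the matched pairs in uniformly random order, with uniformly random
orientations. Time is an even integer $n$ which \emph{decreases} from $M$.
At time $n$, the first $(M-n)/2$ pairs have been exposed, and $O_n$ is the
set of the $n$ remaining half-edges. We write $\PP_n,\E_n$ for conditioning
on the exposed pairs, and $(e,f)$ for the next pair. Thus
$O_{n-2}=O_n\setminus\{e,f\}$.

\begin{lemma}[Law of the next pair]\label{lem:next}
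Let $n\ge d^3$. The conditional law $\mathsf p$ of $(e,f)$ on $O_n^2$ is
symmetric, has uniform marginals, and satisfies
\[
 \mathsf p(e,f)\le\frac2{n^2},\qquad
 \sum_{f\in O_n}\Bigl|\mathsf p(e,f)-\frac1{n^2}\Bigr|\le\frac{Cd^2}{n^2}
 \quad(e\in O_n).
\]
\end{lemma}

\begin{proof}
The conditional matching is uniform over the simple completions of the
exposed pairs, and $\mathsf p(e,f)=n^{-1}\PP_n(e\text{ is matched to }f)$.
Take a completion containing $\{e,f\}$ and one of its oriented pairs $(a,b)$
in $O_n$. Suppose that $v(a)$ is neither equal nor adjacent to $v(e)$, and
likewise $v(b)$ to $v(f)$. At least $n-2d(d+1)$ choices qualify. Replacing
$\{e,f\},\{a,b\}$ by $\{e,a\},\{f,b\}$ gives another simple completion,
which determines the old one and $(a,b)$. Hence
$\mathsf p(e,f)\le n^{-1}(n-2d(d+1))^{-1}$. The numbers
$\mathsf p(e,f)-n^{-2}$ sum to zero over $f$, so their absolute sum is twice
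the sum of their positive parts.
\end{proof}

\subsection{The partial Green function}

Let $P_n$ be the orthogonal projection onto the vectors that are supported
on $O_n$ and sum to zero. It commutes with $\Pi$. Set
\[
 \Pi_n=\Pi(I-P_n)-tmP_n,\qquad G_n=(tJ^T\Pi_nJ-z)^{-1}.
\]
These complex symmetric matrices are known at time $n$, because $\Pi$ fixes
the indicator of $O_n$. Since $\Im G_n=G_n^*(\eta+t^2\Im m\,J^TP_nJ)G_n$,
\begin{equation}\label{eq:ward2}
 t^2\Im m\,|P_nJG_n\bmu|^2\le|\bmu^*G_n\bmu|\qquad(\bmu\in\bC^N).
\end{equation}

Let $U$ be a set of at most four vertices. Put $\wh J\bmu=(J\bmu,\bmu|_U)$
and $\wh P_n=P_n\oplus I$ on $\bC^{\mathcal H}\oplus\bC^U$, and define
\[
 S=S(n)=\theta\,\wh P_n\bigl(m_d-\wh JG_n\wh J^T\bigr)\wh P_n .
\]
We view $S$ as a symmetric matrix indexed by $O_n\cup U$, and write $\sS$
for its $O_n\times O_n$ block. A prime denotes the value at time $n-2$. For
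a matrix $Q$, we denote by $Q_{[ef]}$ its principal $2\times2$ block on
$(e,f)$.

\begin{lemma}[Row bounds and the exact update]\label{lem:update}
For all $i\in O_n\cup U$,
\begin{equation}\label{eq:rows}
 \sum_{a\in O_n}S_{ia}=0,\qquad
 \sum_{a\in O_n}|S_{ia}|^2\le C\Bigl(1+\frac{|S_{ii}|}t\Bigr),\qquad
 \|\sS\|\le C\sqrt d .
\end{equation}
Let $n\ge4$, $W=(P_n\bme_e,P_n\bme_f)$,
$\Omega=W^TW=I_2-n^{-1}\one\one^T$ and
$X=\bigl(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\bigr)$. Then
\begin{equation}\label{eq:update}
 S'=\wh P_{n-2}\,\wt S\,\wh P_{n-2},\qquad
 \wt S=S+SWTW^TS,\qquad T=(\Omega X-S_{[ef]})^{-1}.
\end{equation}
Here $SW$ consists of the columns $e$ and $f$ of $S$. Moreover,
\begin{equation}\label{eq:proj}
 P_{n-2}=P_n-W\Omega^{-1}W^T,\qquad
 P_{n-2}\bme_a=P_n\Bigl(\bme_a+\frac{\bme_e+\bme_f}{n-2}\Bigr)
 \quad(a\in O_{n-2}).
\end{equation}
\end{lemma}

\begin{proof}
The row sums vanish by the definition of $P_n$. Note that $|\theta|\asymp t$
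and $|m_d|\le C$. The second bound in~\eqref{eq:rows} follows
from~\eqref{eq:ward2} with $\bmu=\wh J^T\wh P_n\bme_i$. Taking $\bmu$ in the
range of $J^TP_n$ gives $\|P_nJG_nJ^TP_n\|\le(t^2\Im m)^{-1}$, which proves
the third.

A vector in the range of $P_n$ lies in the range of $P_{n-2}$ exactly when
it is orthogonal to both columns of $W$. This is the first identity
in~\eqref{eq:proj}. For the second, apply $P_n$ to
$P_{n-2}\bme_a=\bme_a-(n-2)^{-1}(\one_{O_n}-\bme_e-\bme_f)$.

Since $\Pi W=WX$, we have $\Pi_{n-2}-\Pi_n=W(X+tm)\Omega^{-1}W^T$. Also
\[
 \bigl(t(X+tm)\Omega^{-1}\bigr)^{-1}=\theta^{-1}\Omega X-m_d\Omega,\qquad
 W^TJG_nJ^TW=m_d\Omega-\theta^{-1}S_{[ef]}.
\]
Woodbury's identity shows that $T$ exists and that
$G_{n-2}=G_n-\theta G_nJ^TWTW^TJG_n$. Insert this into the definition of
$S'$. As $\wh P_{n-2}W=0$, we have
$\theta\wh P_{n-2}\wh JG_nJ^TW=-\wh P_{n-2}SW$, and~\eqref{eq:update}
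follows.
\end{proof}

\subsection{One step of the process}

We track the entries of $S$ together with three averages,
\[
 \alpha_n=\frac1n\Tr\sS,\qquad \beta_n=\frac1{n^2}\Tr\sS^2,\qquad
 D_n=\frac1n\sum_{a\in O_n}|S_{aa}|^2 .
\]
The second will stay close to $\beta_n^*=m^2/(M-(M-n)m^2)$.
By~\eqref{eq:stab},
\begin{equation}\label{eq:betastar}
 |\beta_n^*|\le C/M,\qquad
 \beta^*_{n-2}-\beta^*_n=2\beta_n^*\beta_{n-2}^*=2(\beta_n^*)^2+O(M^{-3}).
\end{equation}
Call the time $n$ \emph{good} if
\begin{equation}\label{eq:good}
 \max_{i,j\in O_n\cup U}|S_{ij}|\le2t,\qquad D_n\le n^{-2/5},\qquad
 |\beta_n-\beta_n^*|\le n^{-11/10},
\end{equation}
and \emph{bad} otherwise.

\begin{lemma}[Increments and drifts]\label{lem:step}
Let $n\ge d^{100}$ and $i,j\in O_n\cup U$. Let $\mathcal A$ be the event
that $i,j\notin\{e,f\}$, and put
$\Delta=\mathbf 1_{\mathcal A}(S'_{ij}-S_{ij})$. If the first condition
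in~\eqref{eq:good} holds, then, with a constant $C_1\ge1$,
\begin{equation}\label{eq:jumps}
 |\Delta|\le C_1t^2,\qquad |\alpha'-\alpha|+|D'-D|\le\frac Cn,\qquad
 |\beta'-\beta|\le\frac{C\sqrt d}{n^2}.
\end{equation}
If $n$ is good, then also
\begin{align}
 |\E_n\Delta|+\E_n|\Delta|^2&\le Cn^{-6/5},\label{eq:dS}\\
 \E_n(\alpha'-\alpha)&=2\alpha\beta+O(n^{-7/5}),\label{eq:da}\\
 \E_n(\beta'-\beta)&=2\beta^2+O(\sqrt d\,n^{-11/5}),\label{eq:db}\\
 \E_n(D'-D)&\le Ctn^{-1}(|\alpha|+n^{-2/5}).\label{eq:dD}
\end{align}
\end{lemma}

\begin{proof}
Write $\av{\cdot}$ for the uniform average over $(e,f)\in O_n^2$. By
Lemma~\ref{lem:next}, $\E_nF\le2\av F$ for $F\ge0$, and
$\E_nF=\av F+O(d^2/n)$ for bounded $F$. By~\eqref{eq:rows},
$\sum_a|S_{ia}|^2\le C$ for every $i$. In particular $|\beta|\le C/n$, the
entries of $\sS^2$ are $O(1)$, and those of $\sS^3$ are $O(\sqrt d)$. Put
\[
 r=|S_{ef}|+|S_{ee}S_{ff}|+n^{-1},\qquad h=|S_{ee}|+|S_{ff}|+r .
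\]
Both are $O(t)$. At a good time, Cauchy--Schwarz gives
\begin{equation}\label{eq:avg}
 \av r+\av{h^2}\le Cn^{-2/5},\qquad
 \max_e\frac1n\sum_f(|S_{ff}|+r)\le Cn^{-1/5}.
\end{equation}
Inverting the $2\times2$ matrix in~\eqref{eq:update}, we find
\begin{equation}\label{eq:T}
 T=\begin{pmatrix}S_{ff}&1\\1&S_{ee}\end{pmatrix}+O(r)=X+O(h).
\end{equation}
Hence, with $\rho_a=|S_{ia}|+|S_{ja}|$,
\begin{equation}\label{eq:tilde}
 \wt S_{ij}-S_{ij}=S_{ie}S_{fj}+S_{if}S_{ej}
 +S_{ie}S_{ff}S_{ej}+S_{if}S_{ee}S_{fj}+O\bigl(r(\rho_e^2+\rho_f^2)\bigr).
\end{equation}
In particular $\wt S_{ee}=S_{ee}+O(r)$, and similarly for $f$. The
bounds~\eqref{eq:jumps} can be read off from the four expansions below,
which use only the first condition in~\eqref{eq:good}.

\proofstep{1. A single entry}
We have $\wt SW=SW(I+TS_{[ef]})$. Thus \eqref{eq:proj} and \eqref{eq:tilde}
give $\Delta=S_{ie}S_{fj}+S_{if}S_{ej}+O(\varepsilon)$ on $\mathcal A$,
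where
\[
 \varepsilon=\rho_e^2(|S_{ff}|+r)+\rho_f^2(|S_{ee}|+r)
 +\frac{\rho_e+\rho_f}n+\frac1{n^2}\le Ct^2 .
\]
Since $\sum_a\rho_a^2\le C$, \eqref{eq:avg} gives
$\av\varepsilon\le Cn^{-6/5}$. Also $\av{\rho_e^2\rho_f^2}\le Cn^{-2}$,
which bounds $\E_n|\Delta|^2$. For the mean, $\av{S_{ie}S_{fj}}=0$ because
the row sums vanish. Therefore
\[
 |\E_nS_{ie}S_{fj}|
 \le\sum_{e,f}|\mathsf p(e,f)-n^{-2}|\,(\rho_e^2+\rho_f^2)\le Cd^2n^{-2}.
\]
Restricting to $\mathcal A$ costs at most
$C\E_n\mathbf 1_{\mathcal A^c}\rho_e\rho_f\le Cn^{-3/2}$. This
proves~\eqref{eq:dS}.

\proofstep{2. The trace}
By \eqref{eq:update} and \eqref{eq:proj},
\begin{align*}
 \Tr\sS'-\Tr\sS&=\Tr\bigl(T(\sS^2)_{[ef]}\bigr)-\Tr\bigl(\Omega^{-1}\wt S_{[ef]}\bigr)\\
 &=2(\sS^2)_{ef}+S_{ff}(\sS^2)_{ee}+S_{ee}(\sS^2)_{ff}-S_{ee}-S_{ff}+O(r).
\end{align*}
As $\av{(\sS^2)_{ef}}=0$, the conditional mean is
$2n\alpha\beta-2\alpha+O(n^{-2/5})$. Now~\eqref{eq:da} follows from
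$(n-2)(\alpha'-\alpha)=\Tr\sS'-\Tr\sS+2\alpha$.

\proofstep{3. The trace of the square}
In the same way,
\begin{align*}
 \Tr(\sS')^2-\Tr\sS^2={}&2\Tr\bigl(T(\sS^3)_{[ef]}\bigr)
   +\Tr\bigl[(T(\sS^2)_{[ef]})^2\bigr]\\
 &-2\Tr\bigl(\Omega^{-1}(\wt\sS^2)_{[ef]}\bigr)
   +\Tr\bigl[(\Omega^{-1}\wt S_{[ef]})^2\bigr],
\end{align*}
where $(\wt\sS^2)_{[ef]}=(I+S_{[ef]}T)(\sS^2)_{[ef]}(I+TS_{[ef]})$.
By~\eqref{eq:T}, the right side equals
\[
 2(\sS^2)_{ee}(\sS^2)_{ff}-2(\sS^2)_{ee}-2(\sS^2)_{ff}
 +O\bigl(\sqrt d\,h+|(\sS^2)_{ef}|+|(\sS^3)_{ef}|\bigr).
\]
For $k=2,3$ we have
$\av{|(\sS^k)_{ef}|^2}\le\|\sS\|^{2k-2}\av{|S_{ef}|^2}\le Cd^2/n$. The
conditional mean is thus $2n^2\beta^2-4n\beta+O(\sqrt d\,n^{-1/5})$. Since
$(n-2)^2(\beta'-\beta)=\Tr(\sS')^2-\Tr\sS^2+(4n-4)\beta$, we
obtain~\eqref{eq:db}.

\proofstep{4. The diagonal}
By~\eqref{eq:proj} and $\sum_a|S_{ae}|\le C\sqrt n$,
\[
 (n-2)D'=\sum_{a\in O_n}|\wt S_{aa}|^2-|\wt S_{ee}|^2-|\wt S_{ff}|^2+O(n^{-1/2}).
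\]
Insert~\eqref{eq:tilde} with $i=j=a$, and use $|S_{aa}|\le2t$ and
$\sum_a|S_{ae}|^4\le Ct^2$. This gives
\begin{align*}
 (n-2)(D'-D)={}&2D-|S_{ee}|^2-|S_{ff}|^2
 +2\Re\sum_a\overline{S_{aa}}\bigl(2S_{ae}S_{af}+S_{ae}^2S_{ff}+S_{af}^2S_{ee}\bigr)\\
 &+O\Bigl(tr+t^2h^2+\sum_a|S_{ae}S_{af}|^2+n^{-1/2}\Bigr).
\end{align*}
The first three terms together have uniform average zero. The next has
uniform average
$4\Re\bigl(\alpha n^{-1}\sum_a\overline{S_{aa}}(\sS^2)_{aa}\bigr)=O(t|\alpha|)$.
The error has mean $O(tn^{-2/5}+n^{-1/2})$. Since
$d^2/n\le n^{-1/2}\le tn^{-2/5}$, this proves~\eqref{eq:dD}.
\end{proof}

\subsection{Persistence of good times}

From now on $U$ is the set of endpoints of the first two exposed edges. It
is known at time $M'=M-4$.

\begin{proposition}[All early times are good]\label{prop:good}
Let $d^{100}\le n_0\le M'$. With probability at least $1-n_0^{-c\sqrt d}$,
every time in $[n_0,M']$ is good.
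\end{proposition}

\begin{proof}
\proofstep{1. Initial values}
We have $G_M=m_dP_\perp+(td-z)^{-1}(I-P_\perp)$. So at time $M$,
\[
 \sS=tm\Bigl(I-JJ^T+\frac{d-1}M\one\one^T\Bigr),\qquad
 S_{xa}=tm\Bigl(\frac1N-\mathbf 1_{v(a)=x}\Bigr),\qquad S_{xy}=O(t/N),
\]
for $x,y\in U$. All entries are at most $t$ in modulus, and
$\Tr\sS^2=m^2(M-d+1)$. The bounds~\eqref{eq:jumps} are deterministic and
hold for every choice of $U$. Applying them twice, we get at time $M'$
\begin{equation}\label{eq:init}
 \max_{i,j}|S_{ij}|\le\frac{3t}2,\qquad |\alpha|+D\le\frac{Cd}M,\qquad
 |\beta-\beta^*|\le\frac{Cd}{M^2}.
\end{equation}

\proofstep{2. The entries}
Fix a time $n_1\in[n_0,M')$, indices $i,j\in O_{M'}\cup U$ and
$\omega\in\{\pm1,\pm\ri\}$. Let $\ell\le2$ be the number of distinct
half-edges among $i,j$. Put $\gamma=(\log n_1)/(10C_1t^2)$, so that
$\gamma\le n_1^{1/40}$ and $e^{\gamma|\Delta|}\le n_1^{1/10}$. Suppose that
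$n>n_1$ is good and $i,j\in O_n\cup U$. Lemma~\ref{lem:next} and
inclusion--exclusion give $\PP_n(\mathcal A)\le(1-2/n)^\ell$. From
$e^u\le1+u+u^2e^{|u|}$ and~\eqref{eq:dS},
\[
 \E_n\bigl[\mathbf 1_{\mathcal A}e^{\gamma\Re(\omega\Delta)}\bigr]
 \le(1-2/n)^\ell\,(1+Cn^{-21/20}).
\]
Let $\mathcal G$ be the event that all times in $(n_1,M']$ are good.
Iterating the last bound, we find
\[
 \E_{M'}\Bigl[\mathbf 1_{\mathcal G}\,\mathbf 1_{i,j\in O_{n_1}\cup U}\,
 e^{\gamma\Re[\omega(S_{ij}(n_1)-S_{ij}(M'))]}\Bigr]\le C(n_1/M')^\ell .
\]
The right sides sum over $i,j,\omega$ to at most $Cn_1^2$. If the first
condition in~\eqref{eq:good} fails at time $n_1$, some entry has moved by at
least $t/2$, and one of the exponents is at least $\gamma t/3$. The
probability that this happens on $\mathcal G$ is therefore at most
$Cn_1^{2-1/(30C_1t)}$. The sum over $n_1\ge n_0$ is at most
$\frac12n_0^{-c\sqrt d}$.

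\proofstep{3. The averages}
Start $\alpha,D,\beta$ at time $M'$, stop them at the first bad time, and
consider their martingale parts. Up to time $n$, their squared increments
sum to at most $C/n$, $C/n$ and $Cd/n^3$, by~\eqref{eq:jumps}. By Azuma's
inequality, the martingales are bounded by $n^{-9/20}$, $n^{-9/20}$ and
$n^{-7/5}$ at every time $n\ge n_0$, outside an event of probability
\[
 C\sum_{n\ge n_0}e^{-cn^{1/10}}\le\tfrac12n_0^{-\sqrt d}.
\]
Work outside this event. Let $n\ge n_0$, and suppose that all times in
$(n,M']$ are good. Below, sums run over even $k\in(n,M']$. By
\eqref{eq:betastar} and \eqref{eq:good},
$\sum_k(|\beta_k|+|\beta_k^*|)\le C$. By \eqref{eq:da}, \eqref{eq:db} and
\eqref{eq:init},
\begin{align*}
 |\alpha_n|&\le Cn^{-2/5}+2\sum_k|\beta_k||\alpha_k|,\\
 |\beta_n-\beta_n^*|&\le C\sqrt d\,n^{-6/5}
   +2\sum_k|\beta_k+\beta_k^*||\beta_k-\beta_k^*|,
\end{align*}
and likewise at all earlier times. Gronwall's inequality gives
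$|\alpha_n|\le Cn^{-2/5}$ and
$|\beta_n-\beta_n^*|\le C\sqrt d\,n^{-6/5}\le n^{-11/10}$.
Then~\eqref{eq:dD} gives
\[
 D_n\le Cd/M+n^{-9/20}+Ctn^{-2/5}\le n^{-2/5},
\]
because $t$ is small. So the last two conditions in~\eqref{eq:good} still
hold at time $n$. With Step~2, this proves the proposition.
\end{proof}

\subsection{Joining the remaining half-edges}

\begin{proof}[Proof of Theorem~\ref{th:green}]
Forcing the two sampled edges to be distinct can only enlarge $U$, so we may
take them to be the first two exposed edges. Put $G=(tA-z)^{-1}$ and
$\Gamma=\Gamma_U(z)$, and choose an even $n\in[N\eta/2,N\eta]$. Since
$\Pi-\Pi_n=P_n(\Pi+tm)P_n$, the resolvent identity gives
\[
 |G_{xy}-(G_n)_{xy}|\le2t\,|P_nJG\bme_x|\,|P_nJG_n\bme_y| .
\]
If $n$ is good and $x,y\in U$, then $|(G_n)_{xy}|\le C$, and
$t|P_nJG_n\bme_y|\le C$ by~\eqref{eq:ward2}. In that case
\[
 \Gamma\le C+C\sqrt\Sigma,\qquad\text{where }\
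 \Sigma=\sum_{x\in U}\sum_{a\in O_n}|G_{x\,v(a)}|^2 .
\]

Now condition on the whole matching and on its first two pairs. This fixes
$G$, $U$ and $\Gamma$. Each half-edge lies in $O_n$ with conditional
probability at most $n/M'\le2\eta/d$. By~\eqref{eq:ward}, the conditional
mean of $\Sigma$ is at most $8\Gamma$. So $\Sigma\le16\Gamma$ with
conditional probability at least $1/2$. If this holds and $n$ is good, then
$\Gamma\le C+4C\sqrt\Gamma$, which forces $\Gamma\le C_0$ for a constant
$C_0$. Hence $\PP(\Gamma>C_0)\le2\PP(n\text{ is bad})$, and
Proposition~\ref{prop:good} completes the proof.
\end{proof}

\section{Loop equations for growing degree}\label{sec:grow}

We first describe the goal of this section and the next. Let $s$ be a
Nevanlinna function, let $w,w_1,\dots,w_p$ be nonreal, and let $F$ be a
polynomial in $s(w_1),\dots,s(w_p)$. Define
\[
 \mathcal L_wF(s)=\bigl(1+s(w)^2+s'(w)\bigr)F
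 +2\sum_{j=1}^p\partial_{w_j}\Bigl[\frac{s(w)-s(w_j)}{w-w_j}\Bigr]
 \frac{\partial F}{\partial s(w_j)},
\]
with the holomorphic extension at $w_j=w$. Let $s_1,\dots,s_K$ be random
particle-generated Nevanlinna functions. We say that they satisfy the
\emph{decoupled loop equations} if their values have finite moments of all
orders and
\begin{equation}\label{eq:loop}
 \E\bigl[\Psi\,\mathcal L_wF(s_\nu)\bigr]=0
\end{equation}
for all $\nu,w,F$ and every $\Psi$ that is either constant or a smooth
compactly supported function of finitely many values of the $s_{\nu'}$,
$\nu'\ne\nu$.

In this section $d\to\infty$ and $d\le(N-1)/2$. We assume that either
$d\le N^{1/200}$ for all $N$ (the \emph{sparse} case) or $d>N^{1/200}$ for
all $N$ (the \emph{dense} case). Put
\[
 b=\frac{N-1-d}N\ge\frac13,\quad q^2=\frac{Ndb}{N-1},\quad
 G(z)=P_\perp(A/q-z)^{-1},\quad m_N=\frac1N\Tr G .
\]
Then $q\asymp\sqrt d$, $G\one=0$, and
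\begin{equation}\label{eq:AG}
 AG=q(P_\perp+zG).
\end{equation}
All spectral parameters satisfy $|\Re z|\le2$ and $c/N\le|\Im z|\le1$. We
write $X\prec d^a$ if $\|X\|_p\le d^{a+\varepsilon}$ for all fixed
$p,\varepsilon>0$ and large $N$, uniformly in the spectral parameters under
consideration. Given $A$, let $(x,k)$ and $(y,l)$ be independent uniform
oriented edges. Expectations include this sampling, and
$\Gamma=\Gamma_{\{x,k,y,l\}}$.

\subsection{Spectral inputs in the dense case}

We use two results, valid for $N^\tau\le d\le N/2$ with $\tau>0$ fixed.
He~\cite[Theorem~4.2]{He} proved, for $0<\delta<\tau/10$ and any
$\varepsilon,D>0$, that with probability $1-O(N^{-D})$
\[
 \max_{u,v}|G_{uv}(z)-\delta_{uv}m_{\rm sc}(z)|
 \le N^\varepsilon\bigl((N\eta)^{-1/4}+d^{-1/4}\bigr),
\]
uniformly for $z=E+\ri\eta$ with $|E|\le\delta^{-1}$ and
$N^{-1+\delta}\le\eta\le\delta^{-1}$. Here $m_{\rm sc}$ is the Stieltjes
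transform of the semicircle law. The normalization in~\cite{He} differs from
$q$ by a factor $1+O(1/N)$, which only rescales $z$ and $G$. Since $\delta$
is arbitrary, \eqref{eq:mono}, \eqref{eq:abs} and the trivial bound
$\|G\|\le CN$ give, in the dense case,
\begin{equation}\label{eq:dense}
 \max_{u,v}|G_{uv}(z)|\le\max_u|G(z)|_{uu}\prec1 .
\end{equation}
Next, put $L=1+\|P_\perp A\|/\sqrt d$, so that always $L\le2\sqrt d$.
Tikhomirov and Youssef~\cite{TY} proved that
\begin{equation}\label{eq:TY}
 \PP(L>C_\tau)\le1/N .
\end{equation}

\subsection{Integration by parts through switchings}

Let $Y=(Y_1,\dots,Y_n)$, where each $Y_j$ is $m_N(z_j)$ or $G_{xx}(z_j)$.
Let $F=\phi(Y)$, where $\phi$ is smooth as a function on $\R^{2n}$. For a
real symmetric matrix $\xi$, define $\partial_\xi$ by
$\partial_\xi G=-G\xi G$ and the chain rule. We write $\partial_{xy}$ when
$\xi=\bme_x\bme_y^T+\bme_y\bme_x^T$. The next lemma bounds
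\[
 \mathcal E=\E\bigl[(1+zG_{xx}(z))F\bigr]-\E\bigl[\partial_{xy}(G_{xy}(z)F)\bigr].
\]

\begin{lemma}[Approximate Gaussian integration by parts]\label{lem:ibp}
\textup{(i)} In the sparse case, suppose that $\Gamma\prec d^\varepsilon$ at
$z,z_1,\dots,z_n$, for some $\varepsilon\ge0$. Then there is a random
variable $\mathcal R\ge1+|Y|$ with $\mathcal R\prec d^{5\varepsilon}$ and
\[
 |\mathcal E|\le d^{-1/2}\,\E[\mathcal R\phi^*],\qquad
 \phi^*=\sup_{|h|\le\mathcal R/\sqrt d}
 \bigl(|\phi|+|\nabla\phi|+|\nabla^2\phi|\bigr)(Y+h).
\]
\textup{(ii)} In the dense case, suppose that $Y_j=m_N(z_j)$ for all $j$,
and that $\phi,\nabla\phi,\nabla^2\phi$ are bounded by a polynomial
independent of $N$. Then $\mathcal E\to0$.
\end{lemma}

\begin{proof}
In this proof, $\Gamma$ is maximized over $z,z_1,\dots,z_n$. Let
$B=\one\one^T-I-A$ be the adjacency matrix of the complement, and put
\[
 \bm a=\bme_x-\bme_l,\quad \bm b=\bme_y-\bme_k,\quad
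 \xi=\bm a\bm b^T+\bm b\bm a^T,\quad \chi=B_{xy}B_{kl},\quad \Phi=G_{xy}(z)F.
\]
If $\chi=1$, the four vertices are distinct, and $A+\xi$ is the simple graph
in which $xk,yl$ are replaced by $xy,kl$. Tildes refer to this graph.

\proofstep{1. The exact identity}
Switching is a bijection, so for deterministic indices
\begin{equation}\label{eq:switch}
 \E[A_{xk}A_{yl}B_{xy}B_{kl}\wt\Phi]=\E[A_{xy}A_{kl}B_{xk}B_{yl}\Phi].
\end{equation}
Summing over the indices and dividing by $(Nd)^2$ gives the first of the
formulas
\begin{align*}
 \E[\chi\wt\Phi]&=\frac1{Nd^2}\E\sum_uA_{xu}(BAB)_{xu}G_{xu}F,&
 \E[\chi\Phi]&=\frac1{Nd^2}\E\sum_uB_{xu}(ABA)_{xu}G_{xu}F .
\end{align*}
The second holds by definition. Since $B=-(I+A)$ on $\one^\perp$,
\[
 BAB=Ndb^2\one\one^T+R,\qquad ABA=d^2b\,\one\one^T-R',
\]
where $R=P_\perp A(I+A)^2$ and $R'=P_\perp A^2(I+A)$. Subtract the two
formulas, and use $BG=-G-AG$, \eqref{eq:AG} and $b/d+1/N=b/q^2$. We obtain
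\begin{equation}\label{eq:exact}
 \frac q{b^2}\,\E[\chi(\wt\Phi-\Phi)]=\E[(1+zG_{xx}+\zeta)F],
\end{equation}
where
\[
 \zeta=-\frac1N+\frac{qG_{xx}}{Nb}
 +\frac q{Nd^2b^2}\sum_u(A_{xu}R_{xu}+B_{xu}R'_{xu})G_{xu}.
\]
By Cauchy--Schwarz and~\eqref{eq:ward},
$|\zeta|\le C\Gamma(d^{-1/2}+N^{-1/2}L^3)$. This is $O(\Gamma d^{-1/2})$ in
the sparse case, and also in the dense case when $L\le C_\tau$. The absolute
row sums of $R$ and $R'$ are $O(d^3)$, so always
$|\zeta|\le C\sqrt d\,(1+\max_u|G_{xu}|)$. By \eqref{eq:dense},
\eqref{eq:TY} and H\"older's inequality, $\E|\zeta F|\to0$ in case (ii).

\proofstep{2. Taylor expansion}
Let $\Gamma_*=\max(\Gamma,\chi\wt\Gamma)$. Identity~\eqref{eq:switch}, with
$\Gamma^p$ in place of $\Phi$, shows that
$\|\Gamma_*\|_p\le2\|\Gamma\|_p$. When $\chi=1$,
\[
 \wt G=G-q^{-1}G\xi\wt G=G-q^{-1}G\xi G+q^{-2}G\xi G\xi\wt G .
\]
By~\eqref{eq:ward}, the entries of $G^2/N$ and $\wt GG/N$ on $\{x,k,y,l\}$
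are $O(\Gamma_*)$. Hence each $Z\in\{G_{xy},Y_1,\dots,Y_n\}$ satisfies
$|\wt Z-Z|\le C\Gamma_*^2/q$ and
$|\wt Z-Z-q^{-1}\partial_\xi Z|\le C\Gamma_*^3/q^2$. Set
\[
 \mathcal R=C'\bigl(\Gamma_*^5+\E[\Gamma^6\mid A,x]^{1/2}+|Y|\bigr)
\]
with $C'$ large. As $|m_N|\le\E[\Gamma\mid A]$, we have
$\mathcal R\prec d^{5\varepsilon}$ in case (i), and $\mathcal R\prec1$ in
case (ii). Taylor's formula gives
\begin{equation}\label{eq:taylor}
 q\chi(\wt\Phi-\Phi)=\chi\,\partial_\xi\Phi+O(d^{-1/2}\Gamma_*^5\phi^*).
\end{equation}

\proofstep{3. Replacing $\chi$ by $b^2$}
In the sparse case, $\E[(\chi-b^2)^2\mid A,x]\le Cd/N\le C/d$. Also
$|\partial_\xi\Phi|\le C\Gamma^3(|\phi|+|\nabla\phi|)(Y)$, and $Y$ depends
only on $(A,x)$. Conditional Cauchy--Schwarz gives
\[
 |\E[(\chi-b^2)\partial_\xi\Phi]|
 \le Cd^{-1/2}\,\E\bigl[\E[\Gamma^6\mid A,x]^{1/2}\phi^*\bigr].
\]

In the dense case, put $\check B=B-b\one\one^T$, so that
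$\|\check B\|\le L\sqrt d$ and
$\chi-b^2=B_{xy}\check B_{kl}+b\check B_{xy}$. The quantity
$\partial_\xi\Phi$ is a sum of boundedly many terms. Each is $\phi(Y)$ or a
first derivative of $\phi$ at $Y$, times a product $\mathcal P$ of two
entries of matrices $Q\in\{G(z),G(z_j)^2/N,G(\bar z_j)^2/N\}$, with indices
in $\{x,k,y,l\}$. By~\eqref{eq:dense}, $\Lambda:=\max_{Q,u}|Q|_{uu}\prec1$.
The spectral decomposition writes $Q_{uv}$ as the inner product of a vector
depending on $u$ with a vector depending on $v$, both of length at most
$\sqrt\Lambda$. Fix $A,x,y$. Taking tensor products, we can write
$\mathcal P=\langle\bm p_k,\bm p'_l\rangle$ with
$|\bm p_k|,|\bm p'_l|\le\Lambda$. Since $k$ and $l$ are independent uniform
neighbors of $x$ and $y$,
\[
 \bigl|\E[\check B_{kl}\mathcal P\mid A,x,y]\bigr|
 =\frac1{d^2}\Bigl|\sum_{k\sim x,\ l\sim y}\check B_{kl}\langle\bm p_k,\bm p'_l\rangle\Bigr|
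 \le\frac{\|\check B\|\Lambda^2}d\le\frac{L\Lambda^2}{\sqrt d}.
\]
The term with $\check B_{xy}$ is handled in the same way, by fixing $A,k,l$.
With~\eqref{eq:TY}, this gives $\E[(\chi-b^2)\partial_\xi\Phi]\to0$.

\proofstep{4. Averaging over $k$ and $l$}
Given $(A,x,y)$, the vectors $\bm a,\bm b$ are independent, with means
$\bme_x-d^{-1}A\bme_y$ and $\bme_y-d^{-1}A\bme_x$, and $\partial_\xi\Phi$ is
bilinear in them. Every factor $d^{-1}A$ stands next to a Green function, so
by~\eqref{eq:AG} it gains $q/d\le d^{-1/2}$. Thus
\[
 \E[\partial_\xi\Phi]=\E[\partial_{xy}\Phi]+O\bigl(d^{-1/2}\E[\Gamma^3\phi^*]\bigr).
\]
Together with \eqref{eq:exact}, \eqref{eq:taylor} and Step~3, this proves
both parts.
\end{proof}

\subsection{Descent to the microscopic scale}

\begin{proposition}[Microscopic moment bound]\label{prop:micro}
Fix $\kappa,c,C>0$. Then $\Gamma(z)\prec1$, uniformly for
$|\Re z|\le2-\kappa$ and $c\le N|\Im z|\le C$.
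\end{proposition}

\begin{proof}
The dense case is~\eqref{eq:dense}, so consider the sparse case. Let
$|E|\le2-\kappa$ and $\eta_0=4d^{100}/N$.

\proofstep{1. The starting height}
We have $q/\sqrt{d-1}\to1$, and the projection $P_\perp$ changes resolvent
entries by $O(1/N)$. Apply Theorem~\ref{th:green} at height $u\eta_0$, or
the trivial bound if $u\eta_0\ge1/2$, and then~\eqref{eq:mono}. This gives
$\PP(\Gamma(E+\ri\eta_0)>Cu)\le u^{-c\sqrt d}$ for all $u\ge1$. Since
$d\to\infty$, we conclude that $\Gamma(E+\ri\eta_0)\prec1$.

\proofstep{2. Improving the diagonal entries}
Fix $\delta\in(0,1/2)$ and $\varepsilon=\delta/100$. We claim that, for
$z=E+\ri\eta$ with $N\eta\ge d^\delta$,
\begin{equation}\label{eq:improve}
 \Gamma(z)\prec d^\varepsilon\quad\Longrightarrow\quad G_{xx}(z)\prec1 .
\end{equation}
Put $P=1+(z+m_N)G_{xx}$. Apply Lemma~\ref{lem:ibp}(i) with $Y=(m_N,G_{xx})$
and $F=P^{p-1}\overline P^p$, where $p\ge2$. Since
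$\partial_{xy}G_{xy}=-G_{xx}G_{yy}-G_{xy}^2$, and $y$ is uniform given
$(A,x)$,
\[
 \E|P|^{2p}=\E\bigl[G_{xy}\partial_{xy}F-G_{xy}^2F\bigr]+\mathcal E .
\]
Here $\partial_{xy}G_{xx}=-2G_{xx}G_{xy}$ and
$\partial_{xy}m_N=-2(G^2)_{xy}/N$. Averaging over $y$ with~\eqref{eq:ward}
bounds the first term by $C(N\eta)^{-1}\E[\mathcal R^2\phi^*]$. Since $P$ is
quadratic in $Y$, we have
$\phi^*\le C_p\mathcal R^4(|P|+\mathcal R^2d^{-1/2})^{2p-3}$. Hence
\[
 \E|P|^{2p}\le C_pd^{-\delta}\,
 \E\bigl[\mathcal R^6(|P|+\mathcal R^2d^{-1/2})^{2p-3}\bigr].
\]
As $\mathcal R\prec d^{\delta/20}$, H\"older's inequality gives
$P\prec d^{-\delta/5}$. The same bound follows for
$\E[P\mid A]=1+(z+m_N)m_N$. For any fixed $D$, both quantities are thus at
most $1/2$ in modulus outside an event of probability $d^{-D}$. When they
are, $|m_N|\le C$, hence $|z+m_N|\ge c$, and so $|G_{xx}|\le C$. On the
exceptional event we use $\Gamma\prec d^\varepsilon$. This
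proves~\eqref{eq:improve}.

\proofstep{3. Iteration}
Suppose that $\Gamma(E+\ri\eta)\prec1$ uniformly for
$\eta\in[\eta_1,\eta_0]$, and let
$\eta_2=\max(d^{-\varepsilon}\eta_1,d^\delta/N)$. By \eqref{eq:mono} and
\eqref{eq:improve}, $G_{xx}\prec1$ uniformly on $[\eta_2,\eta_0]$. The same
holds with $k$, $y$ or $l$ in place of $x$, since each is a uniform vertex.
By~\eqref{eq:ward},
\[
 \Gamma(E+\ri\eta)\le\Gamma(E+\ri\eta_0)
 +\sum_{u\in\{x,k,y,l\}}\int_\eta^{\eta_0}|G_{uu}(E+\ri v)|\,\frac{\mathrm dv}v .
\]
Since $\log(\eta_0/\eta_2)\le C\log d$, we get $\Gamma\prec1$ on
$[\eta_2,\eta_0]$. After $O(1/\delta)$ steps we reach the height
$d^\delta/N$. Then~\eqref{eq:mono} gives $\Gamma\prec d^\delta$ at heights
of order $1/N$, and $\delta$ was arbitrary.
\end{proof}

\subsection{The loop hierarchy}

Let $E_1,\dots,E_K$ be as in the main theorem. Put
$\sigma_\nu=(1-E_\nu^2/4)^{1/2}$ and
\[
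 s_{N,\nu}(w)=\sigma_\nu^{-1}\bigl(m_N(E_\nu+w/(N\sigma_\nu))+E_\nu/2\bigr).
\]
This function is particle-generated, with particles
$N\sigma_\nu(\lambda_j/q-E_\nu)$, $j\ge2$.

\begin{proposition}[Decoupled loop equations, growing degree]\label{prop:grow}
All moments of $s_{N,\nu}(\ri)$ are bounded in $N$. Every subsequential
limit of $(s_{N,1},\dots,s_{N,K})$ satisfies the decoupled loop equations.
\end{proposition}

\begin{proof}
Let $Y_j=m_N(z_j)$, where $z$ and the $z_j$ have the form
$E_\nu+w/(N\sigma_\nu)$ with fixed nonreal $w$ and possibly different $\nu$.
Let $\phi$ have polynomial growth as in Lemma~\ref{lem:ibp}(ii). That lemma
and Proposition~\ref{prop:micro} give $\mathcal E\to0$ in both cases.
Averaging over $x$ and $y$, we get
\begin{equation}\label{eq:finiteloop}
 \E\Bigl[\Bigl(1+zm_N+m_N^2+\frac{m_N'}N\Bigr)\phi
 +\frac2{N^2}\sum_j\partial_{z_j}\Bigl[\frac{m_N(z)-m_N(z_j)}{z-z_j}\Bigr]
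 \partial_j\phi\Bigr]\longrightarrow0 .
\end{equation}
If $\phi$ is not holomorphic, the sum also runs over the conjugate variables
$m_N(\bar z_j)$, with Wirtinger derivatives. Note that
$1+E_\nu m_N+m_N^2=\sigma_\nu^2(1+s_{N,\nu}^2)$. Taking
$\phi=F(s_{N,\nu})$ therefore gives $\E\mathcal L_wF(s_{N,\nu})\to0$.

As in~\cite{BH}, this already bounds the moments. Write $s=s_{N,\nu}$, and
take $w=\ri$ and $F=s(\ri)^{p-1}s(-\ri)^{p+1}$. Then
$s(\ri)^2F=|s(\ri)|^{2p+2}$, while all other terms of $\mathcal L_wF$ are
$O_p(1+|s(\ri)|^{2p+1})$. So $\E|s(\ri)|^{2p+2}$ is bounded.

Finally, take $\phi=\Psi\cdot F(s_{N,\nu})$ with $\Psi$ as
in~\eqref{eq:loop}. If $z$ and $z_j$ belong to different energies, then
\[
 \frac1{N^2}\Bigl|\partial_{z_j}\frac{m_N(z)-m_N(z_j)}{z-z_j}\Bigr|
 \le\frac{C(|m_N(z)|+|m_N(z_j)|)}{N|z-z_j|},
\]
which tends to zero in every $L^p$. The terms of~\eqref{eq:finiteloop} that
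differentiate $\Psi$ thus vanish in the limit. Uniform integrability
gives~\eqref{eq:loop}.
\end{proof}

\section{Loop equations for bounded degree}\label{sec:fixed}

In this section $d\ge3$ is fixed, and $A$ is not normalized. Fix a compact
interval $\mathcal I\subset(-2\sqrt{d-1},2\sqrt{d-1})$. As before, $(x,k)$
and $(y,l)$ are independent uniform oriented edges; $\E_*$ averages over them
with the graph fixed. Following~\cite[Section~3.1]{HHW}, put
$D=\diag(1,-1)$, $V(\lambda)=I_2-\lambda D/d$ and
\[
 W=\tfrac12\bigl(\bme_x+\bme_y-\bme_k-\bme_l,\ \bme_x+\bme_k-\bme_y-\bme_l\bigr).
\]
For a unit eigenvector $\bmu\perp\one$ with eigenvalue $\lambda$, the vector
$\bm g=\sqrt N\,W^T\bmu$ satisfies $\E_*\bm g\bm g^T=V(\lambda)$.

\subsection{Gaussian moments at distinct energies}

The following statement is proved in~\cite{HHW} for moments of order four.
In~\cite{OAI} it is proved for all orders, by induction on the Hermite
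degree, when the eigenvalues lie near one energy. We need all orders at
arbitrary energies, and obtain them by running such an induction on the
entropy estimate of~\cite{HHW}.

\begin{proposition}[Joint moments of the marks]\label{prop:gauss}
For fixed $r$ and $n$ there is $\chi>0$ such that the following holds with
probability $1-o(1)$. For all orthonormal eigenvectors $\bmu_1,\dots,\bmu_r$
with eigenvalues $\lambda^{(1)},\dots,\lambda^{(r)}\in\mathcal I$, the joint
$\E_*$-moments of $\bm g_1,\dots,\bm g_r$ of order at most $n$ are within
$N^{-\chi}$ of those of independent centered Gaussian vectors with
covariances $V(\lambda^{(a)})$.
\end{proposition}

We recall the setting of~\cite[Sections~2.1.6 and~2.2.1]{HHW}. Sample a
uniform vertex and its neighbors in uniform order, and record the values of
all $\sqrt N\bmu_a$ there. The resulting vector is $\mathsf L\bm Y$, where
$\bm Y$ is centered with identity covariance in
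$\mathsf E=(\R\oplus\R^{d-1})^r$, and $\mathsf L$ is a uniformly bounded
linear map. If $\bm Y$ is replaced by a standard Gaussian $\bm Z$, the $r$
channels become independent, and in channel $a$ the root and a neighbor have
variance one and covariance $\lambda^{(a)}/d$. Directions in the summands
$\R$ are called scalar, and those in $\R^{d-1}$ transverse.

The $i$th edge of the star corresponds to a fixed orthogonal projection
$P_i$ of $\mathsf E$, whose range contains the scalar directions. Let
$\mathcal C_i$ be Gaussian conditional expectation given $P_i\bm Z$. Call a
function $h$ on $\mathsf E$ \emph{admissible} if it is invariant under
permutations of the neighbors and each $\mathcal C_ih$ is invariant under
reversal of the $i$th edge. These symmetries act by orthogonal maps which
depend continuously on the eigenvalues. With norms and integrals taken under
the law of $\bm Z$, put
\[
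 Q(h)=\|h\|_2^2-\frac d2\|\mathcal C_1h\|_2^2 .
\]
The density $f_s$ of $\sqrt s\,\bm Y+\sqrt{1-s}\,\bm Z$ relative to this law
is admissible. We use three facts from~\cite{HHW}.
\begin{enumerate}[label=(\alph*),leftmargin=*]
\item (Propositions 2.8, 2.10 and 2.13.) There is $\gamma>0$ such that, with
probability $1-o(1)$, every selection satisfies $|\bm Y|\le B:=(\log N)^C$
and
\[
 \int f_s\log f_s-\frac d2\int\mathcal C_1f_s\log\mathcal C_1f_s\le N^{-\gamma}
 \qquad(0<s\le1/2).
\]
\item (Lemma 2.7 and the first identity in its proof.) If $h$ is admissible
and lies in a Gaussian chaos of positive degree, then $Q(h)\ge0$. If
$Q(h)=0$, then $P_i\nabla h(\bm x)$ depends only on $P_i\bm x$, for each $i$.
\item (Lemma 2.6.) Let $T$ be a symmetric trilinear form on $\mathsf E$ with
$T((I-P_i)\,\cdot,P_i\,\cdot,\cdot)=0$ for all $i$. Then $T$ vanishes
whenever one argument is transverse.
\end{enumerate}

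\begin{proof}[Proof of Proposition~\ref{prop:gauss}]
\proofstep{1. Coercivity in every degree}
Let $h$ be admissible, in the chaos of degree $n\ge3$, with $Q(h)=0$. By (b)
and (c), every third derivative of $h$ involving a transverse direction
vanishes identically. The same is then true of the $n$th derivatives, which
determine $h$. So $h$ depends only on the scalar coordinates. Hence
$\mathcal C_1h=h$ and $0=(1-d/2)\|h\|_2^2$, that is, $h=0$. By compactness
of $\mathcal I^r$ and of the unit sphere of the chaos, there is $c_n>0$ with
$Q(h)\ge c_n\|h\|_2^2$ for all admissible $h$ in this chaos.

\proofstep{2. Induction on the degree}
In terms of the Hermite polynomials $H_\alpha$,
\[
 f_s=1+\sum_{j\ge3}s^{j/2}h_j,\qquad
 h_j=\sum_{|\alpha|=j}\frac{\E H_\alpha(\bm Y)}{\alpha!}H_\alpha .
\]
Each $h_j$ is admissible, because orthogonal maps and the $\mathcal C_i$
preserve every chaos. The one-dimensional bound $|H_j(u)|\le(|u|+\sqrt j)^j$
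gives $\|h_j\|_2\le(CB)^j$, and hypercontractivity gives
$\|h_j\|_3\le2^{j/2}\|h_j\|_2$. Expand (a) using
$|(1+u)\log(1+u)-u-u^2/2|\le C|u|^3$. By (b) and Step~1,
\begin{equation}\label{eq:herm}
 c_ns^n\|h_n\|_2^2\le Q(f_s-1)\le2N^{-\gamma}+C\|f_s-1\|_3^3 .
\end{equation}
Suppose that $\|h_j\|_2\le N^{-\chi}$ for $3\le j<n$, where
$0<\chi\le\gamma/3$; for $n=3$ this is vacuous. Choose $s^{n/2}=N^{-\chi}$.
Then $\|f_s-1\|_3\le CB^nN^{-\chi}$, and~\eqref{eq:herm} gives
$\|h_n\|_2\le N^{-\chi/3}$ for large $N$.

So the moments of $\bm Y$ of each fixed order are Gaussian up to a negative
power of $N$. The same follows for the eigenvector values on one uniform
oriented edge. The $\bm g_a$ are fixed linear functions of two independent
such samples, which proves the proposition.
\end{proof}

\subsection{The joint marked limit}

Let $E_1,\dots,E_K$ depend on $N$, converge to interior points of
$\mathcal I$, and satisfy $N|E_\nu-E_{\nu'}|\to\infty$ for $\nu\ne\nu'$. We
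adapt the arguments of~\cite[Sections~3.1--3.2]{HHW}, which concern one
fixed energy. The index $\nu$ is dropped when only one energy is involved.

Let $a+\ri\sigma$ be the boundary value at $E$ of the Stieltjes transform of
the Kesten--McKay law. With $V=V(E)$ and $z=E+w/(N\sigma)$, define
\begin{align*}
 s_N(w)&=\sigma^{-1}\bigl(N^{-1}\Tr(A-z)^{-1}-a\bigr),\\
 S_N(w)&=\sigma^{-1}V^{-1/2}\bigl(W^T(A-z)^{-1}W-aV+D/d\bigr)V^{-1/2}.
\end{align*}
Fix an orthonormal eigenbasis of $\one^\perp$, and put
$x_j=N\sigma(\lambda_j-E)$ and $\boxi_j=V^{-1/2}\bm g_j$. Since $W^T\one=0$
and $V(\lambda_j)=V(z)-(\lambda_j-z)D/d$,
\begin{equation}\label{eq:mean}
 S_N=s_NI_2+Z_0+O\Bigl(\frac{(1+|w|)(1+|s_N|)}N\Bigr),\qquad
 Z_R=\sum_{j\ge2:\,|x_j|\ge R}\frac{\boxi_j\boxi_j^T-\E_*\boxi_j\boxi_j^T}{x_j-w}.
\end{equation}

With probability $1-O(1/N)$, the edges $(x,k),(y,l)$ can be switched to
$(x,y),(k,l)$. On this event, switching is a measure-preserving involution
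of the graph together with its two sampled edges. By \cite[Lemma~3.1 and the
proof of Proposition~3.7]{HHW}, it satisfies
$|\wt s_N-s_N|\le2\pi/|\Im w|$ and $(\wt s_N,\wt S_N)=\mathcal T(s_N,S_N)$,
where
\begin{equation}\label{eq:inv}
 \mathcal T(s,S)=\Bigl(s-\partial_w\log\det(S+\mathsf qD),\
 -\mathsf qD-(1+\mathsf q^2)\frac{S+\mathsf qD}{\det(S+\mathsf qD)}\Bigr)
\end{equation}
and $\mathsf q=(d-2)/\sqrt{4(d-1)-E^2}$. These are deterministic facts,
valid for each $N$ and $E$. The map $\mathcal T$ is an involution, and
\begin{equation}\label{eq:det}
 \det(S_N+\mathsf qD)\det(\wt S_N+\mathsf qD)=(1+\mathsf q^2)^2 .
\end{equation}

\begin{lemma}[Joint Gaussian representation]\label{lem:marked}
The family $(s_{N,\nu},S_{N,\nu})_{\nu\le K}$ is tight. In every
subsequential limit, the values of $s_\nu$ have all moments, and the
Nevanlinna representation of $s_\nu$ has no linear term. If $\mu_\nu$ is the
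representing measure, then
\begin{equation}\label{eq:series}
 S_\nu(w)=s_\nu(w)I_2+\sum_{x\in\mu_\nu}\frac{\boxi_{\nu,x}\boxi_{\nu,x}^T-I_2}{x-w}.
\end{equation}
Given $(s_1,\dots,s_K)$, the marks $\boxi_{\nu,x}$ are independent standard
Gaussian vectors in $\R^2$, and the series converges in $L^2$. The limit law
is invariant when the limiting maps~\eqref{eq:inv} are applied to all $K$
components at once.
\end{lemma}

\begin{proof}
\proofstep{1. Conditional variance}
For fixed $w$ and $R\ge0$, we claim that with probability $1-o(1)$
\begin{equation}\label{eq:var}
 \E_*\|Z_R(w)\|^2\le C\sum_{|x_j|\ge R}|x_j-w|^{-2}+o(1),
\end{equation}
where $C$ does not depend on $w$ or $R$. Let $\vartheta$ be a continuous
cutoff, supported in $\mathcal I$ and equal to one near $\lim E$. Split
$Z_R$ with the weights $\vartheta(\lambda_j)$ and $1-\vartheta(\lambda_j)$.

The second part is, up to normalization, the centered version of
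$W^Tf_N(A)W$, where $f_N(u)=(1-\vartheta(u))/(u-z)$ converges uniformly on
$[-d,d]$. For a polynomial $f$, the matrix $W^Tf(A)W$ takes one
deterministic value unless the sampled edges are close to each other or to a
short cycle. This exception has probability $o(1)$. By polynomial
approximation, the second part has variance $o(1)$.

In the first part, the entries of $\boxi_j\boxi_j^T$ have bounded variances,
and covariances $O(N^{-\chi})$ for distinct $j$, by
Proposition~\ref{prop:gauss}. The local law of~\cite{HY}, in the form
\cite[Proposition~2.10]{HHW}, says that with probability $1-o(1)$ we have
$N^{-1}\Im\Tr(A-u-\ri\eta)^{-1}\le C$ for all $u\in\mathcal I$ and
$N^{-1+\varepsilon}\le\eta\le1$. As $\eta\Im\Tr(A-u-\ri\eta)^{-1}$ increases
with $\eta$, \eqref{eq:abs} gives $\sum_j|x_j-w|^{-1}\le C_wN^\varepsilon$.
Taking $\varepsilon<\chi/2$ proves~\eqref{eq:var}.

\proofstep{2. Tightness}
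Take $w=\ri v$ with $v\ge1$ fixed. Since $|s_N|\le CN/v$ for large $N$,
\eqref{eq:mean} and \eqref{eq:var} give
$\E_*\|S_N-s_NI_2\|^2\le C(1+|s_N|)$ with probability $1-o(1)$, where $C$ is
independent of $v$. Suppose that $|s_N|>u$ with $u$ large, so that
$|\wt s_N|>u-2\pi$. By~\eqref{eq:det}, the inequality
$\|S_N-s_NI_2\|\le|s_N|/2$ must fail before or after the switching.
Chebyshev's inequality and invariance under switching yield
\[
 \mathsf t(u)\le\frac Cu\,\mathsf t(u-2\pi),\qquad
 \mathsf t(u)=\sup_{v\ge1}\limsup_{N\to\infty}\PP(|s_N(\ri v)|>u).
\]
So $\mathsf t$ decays faster than exponentially. Hence $s_N(\ri)$ and
$S_N(\ri)$ are tight, and every limit has
$\sup_{v\ge1}\E|s(\ri v)|^p<\infty$ for all $p$. This excludes a linear
term.

\proofstep{3. The marks}
For $R\ge2|w|$, the sum in~\eqref{eq:var} is at most $C\Im s_N(\ri R)/R$. By
Step~2, $Z_R(w)\to0$ in probability as $N\to\infty$ and then $R\to\infty$.
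For fixed $R$, the number of indices with $|x_j|<R$ is tight. For large $N$,
these index sets are disjoint for different $\nu$. By
Proposition~\ref{prop:gauss} and the method of moments, the conditional law
of all the corresponding $\boxi_j$, given the graph, approaches a product of
standard Gaussian laws. The $s_{N,\nu}$ are functions of the graph.
So~\eqref{eq:series} follows from~\eqref{eq:mean}, on letting $R\to\infty$
through values for which $\pm R$ are almost surely not atoms of any
$\mu_\nu$.

\proofstep{4. Invariance}
Take a joint limit of the original and the switched families. The two limits
have the same law. Identity~\eqref{eq:det} persists, so the limiting
determinants have no zeros off the real axis. We may therefore pass to the
limit in~\eqref{eq:inv}.
\end{proof}

\subsection{A switching flow that moves one energy}

\begin{proposition}[Decoupled loop equations, bounded degree]\label{prop:fixed}
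Every subsequential limit of $(s_{N,1},\dots,s_{N,K})$ satisfies the
decoupled loop equations.
\end{proposition}

\begin{proof}
Let $\mathcal X=(s_\nu,S_\nu)_{\nu\le K}$ be a limit as in
Lemma~\ref{lem:marked}, and let $\mathcal T$ act on all its components. Fix
$\nu$ and write $(s,S)=(s_\nu,S_\nu)$. Let $\mathcal R_\theta$ conjugate $S$
by the rotation of angle $\theta$ and change nothing else.
By~\eqref{eq:series}, it preserves the law of $\mathcal X$. So does
$\Phi_\theta=\mathcal T\mathcal R_\theta\mathcal T$. Because $\mathcal T$ is
an involution in each component, $\Phi_\theta$ fixes every component other
than $\nu$. In particular, it fixes the weight $\Psi$ in~\eqref{eq:loop}.

On the component $\nu$, this is the flow of \cite[Lemma~3.8]{HHW}. Its
generator $\mathcal V$, computed there by differentiating~\eqref{eq:inv},
satisfies
\[
 \mathcal Vs=2c_2S_{12}',\qquad
 \mathcal VS_{12}=c_1(S_{11}-S_{22})+c_2(1+S_{11}S_{22}+S_{12}^2),
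\]
with $c_1=(1-\mathsf q^2)/(1+\mathsf q^2)$ and
$c_2=2\mathsf q/(1+\mathsf q^2)>0$. Let $\mathcal O=S_{12}(w)F(s)$. Then
$\mathcal V\mathcal O$ has degree at most two in $S$ and $S'$, so it is
integrable by Lemma~\ref{lem:marked}.

We differentiate as in~\cite{HHW}. The function
$\theta\mapsto\mathcal O(\Phi_\theta\mathcal X)$ is rational in
$e^{\ri\theta}$. By stationarity, its derivative
$(\mathcal V\mathcal O)(\Phi_\theta\mathcal X)$ is almost surely integrable
on $[0,1]$, so it has no pole there. Hence
\[
 0=\E\bigl[\Psi\,(\mathcal O(\Phi_1\mathcal X)-\mathcal O(\mathcal X))\bigr]
 =\int_0^1\E\bigl[\Psi\,(\mathcal V\mathcal O)(\Phi_\theta\mathcal X)\bigr]\dd\theta
 =\E[\Psi\,\mathcal V\mathcal O].
\]
Condition on $(s_1,\dots,s_K)$. By~\eqref{eq:series}, the conditional means
of $S_{11}-S_{22}$, $S_{11}S_{22}$ and $S_{12}(w)S_{12}(w')$ are
\[
 0,\qquad s^2,\qquad \sum_{x\in\mu_\nu}\frac1{(x-w)(x-w')}=\frac{s(w)-s(w')}{w-w'} .
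\]
The last equality uses the absence of a linear term. The conditional mean of
$\mathcal V\mathcal O$ is therefore $c_2\mathcal L_wF(s)$, which
proves~\eqref{eq:loop}.
\end{proof}

\section{Identification of the point-process limit}\label{sec:id}

We use the case $\beta=1$ of \cite[Theorem~1.5]{BH}. Let $s$ be a random
particle-generated Nevanlinna function whose values have all moments. If
$\E\mathcal L_wF(s)=0$ for all $w$ and $F$, then the representing measure of
$s$ has the law of $\Theta_1$.

\begin{lemma}[Decoupled equations give independent limits]\label{lem:id}
If $s_1,\dots,s_K$ satisfy the decoupled loop equations, then their
representing measures $\mu_1,\dots,\mu_K$ are independent copies of
$\Theta_1$.
\end{lemma}

\begin{proof}
Fix $\nu$, and take $\Psi\ge0$ as in~\eqref{eq:loop} with $\E\Psi>0$. Under
the probability measure with density $\Psi/\E\Psi$, the function $s_\nu$
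satisfies the hypotheses of the theorem just quoted. Thus
$\E[\Psi f(\mu_\nu)]=\E\Psi\cdot\E f(\Theta_1)$ for bounded measurable $f$.
It follows that $\mu_\nu$ has the law of $\Theta_1$ and is independent of
$(s_{\nu'})_{\nu'\ne\nu}$. This holds for every $\nu$.
\end{proof}

\begin{proof}[Proof of the main theorem]
It suffices to prove convergence along a further subsequence of any given
subsequence. Taking the complement of the graph replaces $d$ by $N-1-d$ and
each nontrivial eigenvalue $\lambda$ by $-1-\lambda$. By~\eqref{eq:norm}, it
replaces $\wh\lambda$ by $-\wh\lambda$. Since $\varrho$ is even and
$\Theta_1$ is invariant under reflection, we may assume $d\le(N-1)/2$. We
may also assume that the energies converge, and that $d$ is either constant
or tends to infinity within the sparse or the dense case.

The energy $E_\nu$ corresponds to the point
\[
 E_\nu^\circ=E_\nu\sqrt{(d-1)(N-d-2)/N}-d/(N-1)
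\]
on the scale of $A$. If $d\to\infty$, apply Proposition~\ref{prop:grow} at
the energies $E_\nu^\circ/q=E_\nu+o(1)$. If $d$ is constant, apply
Lemma~\ref{lem:marked} and Proposition~\ref{prop:fixed} at the energies
$E_\nu^\circ=\sqrt{d-1}\,E_\nu+O(1/N)$. The separation condition is
preserved in both cases. Along a subsequence, the $s_{N,\nu}$ then converge
jointly to a solution of the decoupled loop equations. By
Lemma~\ref{lem:id}, their representing measures converge to independent
copies of $\Theta_1$. These measures differ from the $\mu_{N,E_\nu}$ by a
dilation of factor $1+o(1)$ and, for constant $d$, by one atom that escapes
to infinity. The theorem follows.
\end{proof}

\appendix
\section{Correlation measures and empirical spacings}\label{app}

\begin{proof}[Proof of Theorem~\ref{th:cor}\textup{(i)}]
The sum in the statement is a vaguely continuous function of the counting
measure. It is bounded by $C\mu_{N,E}([-R,R])^k$ for some $R$. By the main
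theorem, it is enough to bound all moments of this count, and we may pass to
subsequences as in Section~\ref{sec:id}. If $d\to\infty$, the count is at
most $C_R\Im s_{N,1}(\ri)$, and Proposition~\ref{prop:grow} applies. If $d$
is constant, it is at most the number of eigenvalues within $C_R/N$ of the
fixed energy $\sqrt{d-1}\,E$. Every power of that number is uniformly
integrable by \cite[Lemma~A.3]{HHW}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:cor}\textup{(ii)}]
Let $f\ge0$ be Lipschitz with compact support in $(0,\infty)$. Let
$\psi\ge0$ be Lipschitz with compact support and $\int\psi=\pi$. For a
counting measure $\mu$ with particles $\dots\ge x_j\ge x_{j+1}\ge\cdots$,
put
\[
 \mathcal F(\mu)=\sum_j\psi(x_j)\,f\bigl((x_j-x_{j+1})/\pi\bigr).
\]
This functional is vaguely continuous. Campbell's formula gives
$\E\mathcal F(\Theta_1)=\int f\dd\mathfrak g$. Let
$\mathcal F_R=\min(\mathcal F,R)$, and let $\mathcal I\subset(-2,2)$ be a
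compact interval. For $E\ne E'$ in $\mathcal I$, the main theorem shows that
$\E\mathcal F_R(\mu_{N,E})\to\E\mathcal F_R(\Theta_1)$ and that the
covariance of $\mathcal F_R(\mu_{N,E})$ and $\mathcal F_R(\mu_{N,E'})$ tends
to zero. The density $\varrho$ is bounded uniformly in $d$. By dominated
convergence,
\begin{equation}\label{eq:lln}
 \int_{\mathcal I}\varrho(E)\bigl(\mathcal F_R(\mu_{N,E})-\E\mathcal F_R(\Theta_1)\bigr)\dd E
 \longrightarrow0\qquad\text{in }L^2 .
\end{equation}

Near $\mathcal I$, the density $\varrho$ is Lipschitz and bounded below,
uniformly in $d$. The $j$th term of $\mathcal F(\mu_{N,E})$ vanishes unless
$\wh\lambda_j$ and $\wh\lambda_{j+1}$ lie within $O(1/N)$ of $E$. In that
case the argument of $f$ is $g_j+O(1/N)$. Also
$\int_{\mathcal I}\varrho(E)\psi(N\pi\varrho(E)(\wh\lambda_j-E))\dd E\le(1+o(1))/N$.
Thus, for every graph,
\[
 \int_{\mathcal I}\varrho(E)\mathcal F_R(\mu_{N,E})\dd E\le\frac1N\sum_jf(g_j)+o(1).
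\]
Combine this with~\eqref{eq:lln}, and let $R\to\infty$ and
$\mathcal I\uparrow(-2,2)$. For every $\varepsilon>0$ we obtain
\[
 \PP\Bigl(\frac1{N-2}\sum_jf(g_j)\ge\int f\dd\mathfrak g-\varepsilon\Bigr)
 \longrightarrow1 .
\]
Since $\mathfrak g$ is a probability measure on $(0,\infty)$, multiplication
by a cutoff extends this bound to every Lipschitz $f$ with values in
$[0,1]$. Applying it to $f$ and to $1-f$ proves the convergence.
\end{proof}

\end{document}
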